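\documentclass[a4paper]{amsart}

\usepackage[english]{babel}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[all]{xy}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem*{theoremA}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\renewcommand{\P}{{\mathbb P}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Dil}{\mathrm{Dil}}
\newcommand{\NS}{\mathrm{NS}}
\newcommand{\Sym}{\mathrm{Sym}}

\title[Triangle varieties and Lagrangian germs]{On triangle varieties and algebraic approximation of Lagrangian germs for hyper-K\"ahler manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Hyper-K\"ahler varieties; Lagrangian subvarieties; Triangle varieties; Surface decomposition; Algebraic approximation}

\begin{document}

\begin{abstract}
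Bazhov found a Lagrangian subvariety, the variety of triangles, in the cube of a general Debarre--Voisin fourfold. We prove that every holomorphic Lagrangian germ at a general point of this cube can be approximated by algebraic Lagrangian subvarieties, both to any finite order and uniformly. The result holds for all powers of all projective fourfolds of $K3^{[2]}$ type, and of all surface decomposable hyper-K\"ahler manifolds of any dimension. In particular, a surface decomposition always gives triangle varieties.
\end{abstract}

\maketitle

\section*{Introduction}

Let $Y$ be a projective hyper-K\"ahler manifold of dimension $2n$: it is simply connected, and its holomorphic 2-forms are the multiples of a symplectic form $\sigma$. We write $\sigma_i$ for the pull-back of $\sigma$ from the $i$-th factor of $Y^k$. Following Voisin \cite{V}, a \emph{triangle variety} is an irreducible subvariety of $Y^3$ which is Lagrangian for $\sigma_1+\sigma_2+\sigma_3$, dominates each factor, and is generically finite over its image in each product of two factors.

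The triangle varieties in the literature come from the geometry of particular examples.
\begin{enumerate}
\item (Shen and Vial, \cite{SV}) For the variety of lines of a cubic fourfold, one takes the triples of lines cut out by a plane.
\item (Bazhov, \cite{Baz}) For a general Debarre--Voisin fourfold in $Gr(6,10)$, see \cite{DV}, one takes the closure of the set of triples of the form $(K_2\oplus K_3,K_3\oplus K_1,K_1\oplus K_2)$, where the $K_i$ are independent 3-dimensional spaces. The main theorem of \cite{Baz} says that this sixfold is Lagrangian.
\item (Voisin, \cite{V}) Most of the other explicitly constructed families also carry a triangle variety.
\end{enumerate}
Voisin also introduced \emph{surface decompositions}, which identify $(Y,\sigma)$ with a product of surfaces up to a generically finite correspondence. She constructed them for most explicit families and suggested that they always exist. She noted that a surface decomposition gives a triangle variety provided that the surfaces themselves have one. The Beauville--Voisin conjecture, which motivated \cite{Baz}, was recently proved for very general Debarre--Voisin fourfolds in \cite{Ak}.

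We show that the existence of one Lagrangian subvariety of $Y^3$ can be replaced by a statement about all Lagrangian germs.

\begin{theoremA}
(Theorems \ref{th_approx} and \ref{th_four})
Let $Y$ be a projective hyper-K\"ahler manifold which is of $K3^{[2]}$ type, or is surface decomposable of any dimension. There is a dense Zariski open set $U\subset Y$ with the following property. For any $k\geq1$ and any signs $a_i=\pm1$, every holomorphic germ in $U^k$ which is Lagrangian for $\sum a_i\sigma_i$ has contact of arbitrarily high order with algebraic Lagrangian subvarieties of $Y^k$, and is a uniform limit of branches of such subvarieties.

For $K3^{[2]}$ type, the weights $a_i$ may be any numbers $\pm2^m$ with $m\in\Z$. They may be any non-zero rational numbers if, in addition, $\NS(Y)_\Q$ contains a class of Beauville--Bogomolov square $6$.
\end{theoremA}

Thus a triangle variety passes through each point of $U^3$, with any prescribed general Lagrangian tangent space. It also follows that the hypothesis on the surfaces in Voisin's remark can be dropped. The Lagrangian condition is a differential equation, so Artin approximation does not apply to it. Indeed, a very general abelian variety of dimension $2n\geq4$ has no Lagrangian subvariety at all.

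The proof has three parts. First, moving a curve in one factor of a triangle variety of surfaces produces many local algebraic symplectic maps, and two triangle varieties with different ``directions'' produce enough of them. This part follows the pattern of Anders\'en--Lempert theory \cite{AL}; its linear algebra is modelled on that of stabiliser states \cite{BFG}. Second, we find the two triangle varieties by comparing a surface decomposition with its Galois conjugates. Third, we treat fourfolds of $K3^{[2]}$ type by means of the monodromy of O'Grady's tenfold.

Several questions remain open. We do not know whether odd primes can occur in the weights for every fourfold of $K3^{[2]}$ type, nor whether one can take $U=Y$. In higher dimension the surface decomposition remains a hypothesis. Finally, Bazhov's triangles satisfy a relation in a Chow group, and we claim no such relation for ours.

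\section{Constructions and statements of the main results}

\subsection{Constructions}

We work over $\C$. A \emph{pair} is a smooth projective variety $Y$ with a generically non-degenerate holomorphic 2-form $\omega_Y$. We write $aY$ for $(Y,a\omega_Y)$, and give a product the sum of the forms. Two pairs are \emph{isogenous}, $Y\sim Y'$, if some smooth projective variety has generically finite surjective maps to both, and the two pull-back forms agree. This is an equivalence relation, so
$$
\Dil(Y)=\{a\in\C^*:\ Y\sim aY\}
$$
is a group. A projective hyper-K\"ahler manifold is \emph{surface decomposable} in the sense of \cite{V} when it is isogenous to a product of two-dimensional pairs.

A germ of a complex submanifold of an algebraic variety is \emph{algebraic} if its Zariski closure has the same dimension. A holomorphic map is algebraic if its graph is. These notions are stable under composition, inversion, transverse intersection and images by immersions. The Zariski closure of an algebraic Lagrangian germ is an irreducible Lagrangian subvariety. We take germs of pairs only at points where the form is non-degenerate, and $\cong$ denotes an algebraic symplectic isomorphism of germs. Pairs with isomorphic germs are isogenous.

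For fourfolds we need an auxiliary variety. Let $S_0$ be a K3 surface with a generic polarisation, let $X=S_0^{[2]}$, and let $M$ be the moduli space of semistable sheaves on $S_0$ with Mukai vector $(2,0,-2)$. Its singular locus is the symmetric square $X^{(2)}$, which parametrises sums $I\oplus J$ of ideal sheaves. Blowing up this reduced locus gives a diagram
\begin{equation}
\label{diag}
\xymatrix{
&\Sigma\ar[d]\ar@{^{(}->}[r]&Z\ar[d]^{\pi}\\
X\times X\ar[r]&X^{(2)}\ar@{^{(}->}[r]&M.}
\end{equation}
We denote all Beauville--Bogomolov forms by $q$.

\begin{theorem}[\cite{OG1,LS,Rap,PR}]
\label{th_OG}
The variety $Z$ is a hyper-K\"ahler tenfold, and $\Sigma$ is a prime divisor. The fibre of $\pi$ over $I\oplus J$ is $\P\,\mathrm{Ext}^1(I,J)=\P^1$ if $I\neq J$, and a smooth quadric threefold if $I=J$. There is a Hodge isometry $H^2(M,\Z)=H^2(X,\Z)$, under which a class $y$ pulls back to $y_1+y_2$ on $X\times X$. Moreover,
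$$
H^2(Z,\Q)=H^2(X,\Q)\perp\Q\Sigma,\qquad q(\Sigma)=-6,\qquad \int_Zy^{10}=945\,q(y)^5.
$$
\end{theorem}

\subsection{Statements of the main results}

Let $\dim Y=2n$ and $a_1,\ldots,a_k\in\C^*$. A \emph{polygon variety} with weights $a_i$ is an irreducible $nk$-dimensional subvariety of $Y^k$ which is Lagrangian for $\sum a_i\sigma_i$, and whose projection to each partial product $Y^J$ is dominant or generically finite over its image. The weights $(1,1,1)$ give triangle varieties. Two germs of submanifolds have \emph{contact of order $r$} if they have parametrisations with the same $r$-jet.

\begin{theorem}
\label{th_approx}
Let $Y$ be a surface decomposable projective hyper-K\"ahler manifold. Then $-1\in\Dil(Y)$, and there is a dense Zariski open set $U\subset Y$ such that the following holds. Let $k\geq1$, let $a_1,\ldots,a_k\in\Dil(Y)$, and let $\mathcal L$ be a germ of a complex submanifold at a point $y\in U^k$, Lagrangian for $\sum a_i\sigma_i$.
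\begin{enumerate}
\item \label{it_jet} For every $r$, some algebraic Lagrangian germ at $y$ has contact of order $r$ with $\mathcal L$.
\item \label{it_unif} Some parametrisation of $\mathcal L$ by a small ball is a uniform limit of immersions whose images lie in algebraic Lagrangian subvarieties.
\item \label{it_pol} A polygon variety with weights $a_i$ passes through $y$. In particular, $Y$ has a triangle variety.
\end{enumerate}
\end{theorem}

The second theorem makes this unconditional for the Debarre--Voisin fourfolds and all their projective deformations.

\begin{theorem}
\label{th_four}
Let $X$ be a projective hyper-K\"ahler fourfold of $K3^{[2]}$ type.
\begin{enumerate}
\item \label{it_two} The fourfold $X$ is surface decomposable and $2\in\Dil(X)$. Hence Theorem \ref{th_approx} applies to $X$ with all weights $\pm2^m$.
\item \label{it_all} If $\NS(X)_\Q$ contains a class of square $6$, then $\Q^*\subset\Dil(X)$.
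\end{enumerate}
\end{theorem}

By Meyer's theorem, the hypothesis of (\ref{it_all}) holds when the Picard number $\rho(X)$ is at least $4$. It also holds for all polarised fourfolds with $q(h)=6m^2$.

For the very general such polarised fourfold, the range of weights is optimal: the weights of a polygon variety $P$ must be proportional to rational numbers. Indeed, the transcendental Hodge structure has endomorphism field $\Q$, so the space of linear relations among the $\sigma_i$ on a resolution of $P$ is defined over $\Q$. If $\sum b_i\sigma_i=0$ is such a relation, then $\mathrm{diag}(b_i/a_i)$ preserves the Lagrangian tangent spaces of $P$. The condition on projections prevents a general tangent space from splitting, so $b$ is proportional to $a$.

\section{Proofs of the main results}

We first deduce both theorems from the results of the three subsections below.

\begin{proof}[Proof of Theorem \ref{th_approx}]
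By Proposition \ref{prop_flex}, we have $Y\sim S^n$ for a surface $S$ with a flexible point $p$ (this notion is defined in \S\ref{sub_local}). Lemma \ref{l_triangle} gives $S\sim-S$, so $-1\in\Dil(Y)$. An isogeny is generically \'etale on both sides. Hence Proposition \ref{prop_local}(\ref{loc_open}) gives a dense Zariski open set $U\subset Y$, at each point of which the germ of $Y$ is isomorphic to $(S,p)^n$. For $a\in\Dil(Y)$, a general point of an isogeny $Y\sim aY$ then gives $a(S,p)^n\cong(S,p)^n$. Therefore
$$
(a_1Y\times\cdots\times a_kY,\ y)\cong(S,p)^{nk}.
$$

A product of $nk$ smooth algebraic curve germs is an algebraic Lagrangian germ $\mathcal L_0$. By the Darboux--Weinstein theorem, $\mathcal L=\phi(\mathcal L_0)$ for a holomorphic symplectic automorphism $\phi$ of the germ. Applying Proposition \ref{prop_local}(\ref{loc_jet}) and (\ref{loc_unif}) to $\phi$ proves (\ref{it_jet}) and (\ref{it_unif}).

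For (\ref{it_pol}), it is enough to find a Lagrangian subspace of $T_yY^k$ all of whose projections have maximal rank, and to apply (\ref{it_jet}) with $r=1$. A Lagrangian subspace surjects onto the factors in $J$ if and only if it injects into the remaining factors. So we need surjectivity for each $J$ with $|J|\leq k/2$. Each of these conditions is open in the irreducible Lagrangian Grassmannian. It is non-empty: take the graph of an anti-symplectic isomorphism from the factors in $J$ to $|J|$ other factors, and add any Lagrangian subspace of the rest.
\end{proof}

A cycle on $Y\times Y'$ with real coefficients will be called \emph{compatible from $Y$ to $Y'$} if $\omega_Y-\omega_{Y'}$ vanishes on the smooth part of each component. We use three standard facts.
\begin{enumerate}
\item[(C1)] A compatible cycle $\Gamma$ satisfies $[\Gamma]\cup(\omega_Y-\omega_{Y'})=0$. The converse holds for effective cycles: integrate against the conjugate form and a power of a K\"ahler class.
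\item[(C2)] A composition of compatible cycles is represented by a compatible cycle. Indeed, a holomorphic form which vanishes on a variety vanishes on all its subvarieties, by resolution of singularities, and the refined intersection product is supported on the set-theoretic intersection.
\item[(C3)] If $Y$, $Y'$ and a compatible cycle have the same dimension, and the cycle has non-zero degree over $Y'$, then $Y\sim Y'$. Indeed, on a component dominating $Y'$ the common 2-form is generically non-degenerate, so this component dominates $Y$ too.
\end{enumerate}

\begin{proof}[Proof of Theorem \ref{th_four}]
The statements are birationally invariant, so by Lemma \ref{l_tenfold} we may assume that $X$ sits in a diagram (\ref{diag}). Choose an ample class $h$ as in Lemma \ref{l_three}, and put
\begin{equation}
\label{eq_ell}
s=\sqrt{q(h)/6},\qquad \ell=h-s\Sigma,\qquad \ell'=h+s\Sigma.
\end{equation}
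The classes $\ell,\ell'\in\NS(Z)_\R$ are isotropic. The same lemma gives a surface $B$ and compatible 7-cycles $\Omega_i$ from
$$
Y_1=2X,\qquad Y_2=X,\qquad Y_3=B\times B
$$
to $Z$, whose general fibres $F_i$ over $Y_i$ satisfy $\ell^3F_i=-\ell'^3F_i\neq0$. Let $\Pi$, $a$ and $\lambda\in\{\ell,\ell'\}$ be as in Proposition \ref{prop_proj}. By (C2), the 4-cycle ${}^t\Omega_j\circ\Pi\circ\Omega_i$ is compatible from $Y_i$ to $aY_j$. Its degree over $Y_j$ is
$$
\Pi_*(\Omega_{i*}1)\cdot F_j=(\lambda^3F_i)\,(\ell^3F_j)\int_{Y_i}(\omega_{Y_i}\overline{\omega}_{Y_i})^2\neq0.
$$
So $Y_i\sim aY_j$ by (C3). The value $a=1$ is always allowed, and gives $2X\sim X\sim B\times B$. This proves (\ref{it_two}). If $\rho(X)=1$ and $s\in\Q$, then every $a\in\Q^*$ is allowed, which proves (\ref{it_all}) in Picard number one.

In the general case of (\ref{it_all}), the rational points of the quadric $q=6$ in $\NS(X)_\R$ are dense, so there is an ample class of square $6m^2$. Put $X$, with this polarisation, in a smooth projective family over an irreducible base whose very general member has Picard number one. Consider the members $X_t$ having an effective compatible 4-cycle from $X_t$ to $aX_t$ of positive degree over the second factor. By (C1) and the properness of relative Chow varieties, they form a countable union of closed subvarieties of the base. This union contains the very general point, so it is the whole base. We conclude by (C3).
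\end{proof}

\subsection{Technical lemmas: local part}
\label{sub_local}

Let $S_1,S_2,S_3$ be germs of two-dimensional pairs, with tangent planes $V_i$. A \emph{triangle germ} is an algebraic Lagrangian germ $T\subset S_1\times S_2\times S_3$ whose three projections are submersions.

Let $\Lambda$ be its tangent space. Since $\Lambda$ is Lagrangian and surjects onto $V_i$, we have $\Lambda\cap V_i=0$. So the kernel of each map $\Lambda\to V_j$ is a line with non-zero components in the two other planes. By isotropy, the two lines obtained in this way in $V_i$ coincide. We call this line $l_i$ the \emph{direction} of $T$ in $S_i$. The preimage of $l_i$ in $\Lambda$ is a plane containing the three kernels, so it is a plane $\Lambda_0$ independent of $i$. Choose linear forms $x_i$ with kernel $l_i$ which agree on $\Lambda$. Completing them to suitable symplectic coordinates $(x_i,y_i)$, we get
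\begin{equation}
\label{eq_normal}
\Lambda=\{x_1=x_2=x_3,\ y_1+y_2+y_3=0\}.
\end{equation}

A point $p$ of a surface $S$ is \emph{flexible} if $(S,p)$ is a factor of two triangle germs with different directions in $T_pS$.

\begin{lemma}
\label{l_triangle}
Let $T$ be a triangle germ, and let $p$ be the base point of $S_1$.
\begin{enumerate}
\item We have $S_i\cong S_j\cong-S_j$ for all $i,j$.
\item There are a function $w$ and a vector field $\xi$ near $p$, with $w(p)=0$, $\ker dw_p=l_1$ and $0\neq\xi(p)\in l_1$, having the following property. For each $r\geq0$, the field $w^r\xi$ is the initial velocity of a holomorphic family $\psi_{r,t}$ of algebraic symplectic maps with $\psi_{r,0}=\mathrm{id}$. These maps are defined, for small $t$, on a neighbourhood of $p$ independent of $r$. For $r\geq1$, in coordinates centred at $p$,
$$
\psi_{r,t}(z)=z+t\,w(z)^r\xi(p)+O(|z|^{r+1}).
$$
\end{enumerate}
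\end{lemma}

\begin{proof}
Take algebraic coordinates $(w_3,u)$ centred at the base point of $S_3$, with $\ker dw_3=l_3$ there. The projection $z$ to $S_1$ and the function $u$ are coordinates on $T$. Write $W(z,u)$ for the restriction of $w_3$ to $T$, and $P(z,u)$ for the projection to $S_2$. At the origin we have $\partial_uW=0$ and $0\neq\partial_uP\in l_2$.

The 2-form of $S_3$ vanishes on the curve $u=0$. So $\phi=P(\cdot,0)$ is an isomorphism $S_1\cong-S_2$. By symmetry $S_2\cong-S_3$ and $S_3\cong-S_1$, and (1) follows.

Now use the curve $u=tw_3^r$ instead. Its preimage in $T$ is a graph $u=u_t(z)$, and we set
$$
\psi_{r,t}(z)=\phi^{-1}\bigl(P(z,u_t(z))\bigr),\qquad w=W(\cdot,0),\qquad \xi=(d\phi)^{-1}\partial_uP(\cdot,0).
$$
The maps $\psi_{r,t}$ are algebraic and symplectic. The description of $\Lambda_0$ gives $\ker dw_p=l_1$ and $d\phi(l_1)=l_2$. The equation $u_t=tW(z,u_t)^r$ gives $\partial_tu_t|_{t=0}=w^r$, and also $u_t=tw^r+O(|z|^{r+1})$ for $r\geq1$. This proves (2).
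\end{proof}

\begin{proposition}
\label{prop_local}
Let $p\in S$ be a flexible point, and let $\phi$ be a holomorphic symplectic automorphism of the germ $(S,p)^N$.
\begin{enumerate}
\item \label{loc_open} We have $(S,p')\cong(S,p)$ for all $p'$ in a dense Zariski open subset of $S$.
\item \label{loc_jet} For every $r$, some algebraic symplectic automorphism of $(S,p)^N$ has the same $r$-jet as $\phi$.
\item \label{loc_unif} Near the base point, $\phi$ is a uniform limit of algebraic symplectic maps.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $(w,\xi,\psi)$ and $(w',\xi',\psi')$ be given by Lemma \ref{l_triangle} for the two triangle germs.

(\ref{loc_open}) The map $(t,t')\mapsto\psi'_{0,t'}\psi_{0,t}(p)$ is a local isomorphism, so the assertion holds on a Euclidean neighbourhood of $p$. Let $k_0$ be a countable algebraically closed field of definition of $S$, its form and $p$. The neighbourhood contains a point $p'$ which is generic over $k_0$. Normalising the closure of the graph, we represent the isomorphism $(S,p')\cong(S,p)$ by a pointed surface with two \'etale maps to $S$. Spread these data out over a variety of finite type over $k_0$. The specialisations of $p'$ fill a dense constructible subset of $S$, while $p$ stays fixed.

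(\ref{loc_jet}) Let $G_N$ be the group of algebraic symplectic automorphisms of $(S,p)^N$. The differentials of $\psi_{1,t}$ and $\psi'_{1,t}$ are transvections in two different directions. Hence $G_1\to SL_2(\C)$ is surjective. By this fact, Lemma \ref{l_triangle}(1) and (\ref{eq_normal}), there are triangle germs in $S\times(-S)\times S$ and in $S\times(-S)\times(-S)$ with tangent spaces
$$
\{x_1=x_1'=x,\ y_1'=y_1+y\}\qquad\text{and}\qquad\{x_2=x_2'=y,\ y_2'=y_2+x\},
$$
where $(x,y)$ are the coordinates on the third factor. Their fibre product over this factor is smooth. It projects to the graph of an element $\chi\in G_2$ with differential
$$
(x_1,y_1,x_2,y_2)\mapsto(x_1,\ y_1+x_2,\ x_2,\ y_2+x_1).
$$

Identify $\mathfrak{sp}_{2N}$ with the quadratic Hamiltonians. As a module over $\mathfrak{sl}_2^N$ it is the sum of $\mathfrak{sl}_2^N$ and the distinct irreducible modules $V_i^*\otimes V_j^*$, $i<j$. Conjugation by $\chi$ turns $y_1^2$ into $(y_1+x_2)^2$, which has a non-zero mixed term. We can do this for every pair of factors. Thus $SL_2^N$ and these conjugates generate $Sp_{2N}$, which settles the case $r=1$.

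Let $r\geq2$. The terms of degree $r$ of the symplectic germs with trivial $(r-1)$-jet are Hamiltonian vector fields, and they add under composition. They form the irreducible $Sp_{2N}$-module of homogeneous Hamiltonians of degree $r+1$. Those which come from $G_N$ form an $Sp_{2N}$-stable subgroup. This subgroup contains a complex line, thanks to the maps $\psi_{r,t}$, so it is the whole module. We conclude by induction on $r$.

(\ref{loc_unif}) Choose holomorphic Darboux coordinates at $p$, and a small ball $\mathbb B$ in these coordinates. Let $\mathfrak a$ be the set of functions $H\in\mathcal O(\mathbb B^N)$ such that, for every $c\in\C$, each map of the Hamiltonian flow of $cH$ is a uniform limit of algebraic symplectic maps on relatively compact open subsets of its domain. The Euler and Trotter product formulas \cite[\S4.8]{For} show that $\mathfrak a$ is a closed Lie subalgebra for the Poisson bracket. They also show that it contains the Hamiltonians of the initial velocity of any holomorphic family of algebraic symplectic maps starting at the identity.

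Both $\xi$ and $w\xi$ preserve $\omega_S$, so the contraction of $\omega_S$ with $\xi$ is $g(w)\,dw$ for a function $g$ with $g(0)\neq0$. Likewise $\xi'$ gives $\tilde g(w')\,dw'$. Taking brackets, we see that on each factor $\mathfrak a$ contains all the functions
$$
w^r\,w'^{\,r'}\,g(w)\,\tilde g(w')\,\{w,w'\}.
$$
Their span is dense in the holomorphic functions on a small bidisc in the coordinates $(w,w')$, and we may assume that this bidisc contains $\mathbb B$. Hence $\mathfrak a$ contains all polynomials in the Darboux coordinates of a single factor. In particular $\mathfrak a$ is stable under $SU(2)^N$, because this group preserves $\mathbb B^N$ and consists of flows of elements of $\mathfrak a$.

Conjugating $\psi_{1,t}$ by an element of $G_1$ and then by $\chi$, we find, for $\mathbb B$ small enough, a function in $\mathfrak a$ with quadratic part $(y_1+x_2)^2$. Averaging against a character of $SU(2)^N$ extracts its term in $V_1^*\otimes V_2^*$. As in (\ref{loc_jet}), it follows that $\mathfrak a$ contains $\mathfrak{sp}_{2N}$, and then all polynomials.

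Finally, join $\phi$ to its linear part by the maps $t^{-1}\phi(tz)$, and join the linear part to the identity in $Sp_{2N}$. Near the origin this path is the flow of a time-dependent Hamiltonian. Approximate that Hamiltonian by one which is polynomial in $z$ and piecewise constant in time. Then $\phi$ is approximated by compositions of flows of elements of $\mathfrak a$.
\end{proof}

\subsection{Technical lemmas: existence of a flexible point}

The next lemma extracts triangle germs from two different product decompositions of one germ.

\begin{lemma}
\label{l_mix}
Let $\phi:S_1\times\cdots\times S_n\cong S'_1\times\cdots\times S'_n$ be an isomorphism of products of germs of surfaces, with tangent planes $V_i$ and $V'_j$.
\begin{enumerate}
\item If the block $V_i\to V'_j$ of $d\phi$ is non-zero, then $S_i\cong S'_j$.
\item Either $d\phi$ maps each $V_i$ onto some $V'_j$, or the base point of some $S_i$ is flexible.
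\end{enumerate}
\end{lemma}

\begin{proof}
Put $S_{n+j}=-S'_j$. The graph $\mathcal G$ of $\phi$ is Lagrangian in $\prod_{i=1}^{2n}S_i$. Every Lagrangian subspace is transverse to a coordinate one. So in suitable symplectic coordinates $(x_i,y_i)$ on the $2n$ tangent planes, the tangent space of $\mathcal G$ is $y=Ax$ with $A$ symmetric.

Call two indices \emph{linked} if they are equal or are joined by a chain of non-zero entries of $A$. The tangent space is a direct sum over the classes of linked indices. Replace $y_i$ by $y_i+d_ix_i$, with $d=\mathrm{diag}(d_i)$ general. The tangent space becomes $x=Ky$, where
$$
K=(A+d)^{-1}=\sum_{m\geq0}(-d^{-1}A)^md^{-1}.
$$
We have $K_{ij}\neq0$ exactly when $i$ and $j$ are linked. Indeed, a shortest chain from $i$ to $j$ is determined by its set of vertices, so it contributes to this expansion a monomial which no other chain contributes.

Extend each $y_i$ to an algebraic function on $S_i$ vanishing at the base point. These functions are coordinates on $\mathcal G$. For a set of indices $J$, the locus $\{y_i=0,\ i\notin J\}$ in $\mathcal G$ projects to an algebraic Lagrangian germ $\mathcal G_J\subset\prod_{i\in J}S_i$, because it maps to a curve in each of the other factors. The tangent space of $\mathcal G_J$ is given by the principal submatrix $K_J$. If $J$ consists of two linked indices $i,j$, then $\mathcal G_J$ is the graph of an isomorphism $S_i\cong-S_j$. This proves (1).

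Since $\mathcal G$ is the graph of an isomorphism, the block $(K_{i,n+j})_{1\leq i,j\leq n}$ is invertible. So each class contains as many indices $\leq n$ as indices $>n$. If all classes have two elements, the first alternative of (2) holds. Otherwise the block has a non-zero $2\times2$ minor within one class. After renumbering, the corresponding $\mathcal G_J$ is the graph of an isomorphism $S_1\times S_2\cong S'_1\times S'_2$. We use it to identify the two germs. Since $K_J$ has no zero entries, $V'_2$ differs from $V_1$ and from $V_2$.

Take a general vector $v\in V'_2$, and write $v=v_1+v_2$ with $0\neq v_i\in V_i$. Let $C\subset S'_2$ be a smooth algebraic curve tangent to $v$. The threefold $S'_1\times C$ embeds as a Lagrangian germ in $S_1\times S_2\times(-S'_1)$. Its tangent space is $v^\perp$, which meets $V_i$ in $\C v_i$. So it is a triangle germ, with direction $\C v_i$ in $S_i$ for $i=1,2$. If neither direction varied with $v$, then $V'_2$ would be the isotropic plane $\C v_1+\C v_2$, which is absurd. Hence the base point of $S_1$ or of $S_2$ is flexible.
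\end{proof}

\begin{proposition}
\label{prop_flex}
Let $Y$ be a surface decomposable projective hyper-K\"ahler manifold of dimension $2n$. Then $Y\sim S^n$ for a surface $S$ with a flexible point.
\end{proposition}

\begin{proof}
Choose a generically finite cover $\Gamma\to Y$ and maps $f_i:\Gamma\to S_i$ which realise a surface decomposition, so that $\sigma$ pulls back to $\sum f_i^*\omega_i$. We may assume that $\C(\Gamma)/\C(Y)$ is Galois, with group $G$. At a general point of $\Gamma$, each $g\in G$ gives an isomorphism $(f_i\circ g)_i$ of the germ of $\Gamma$ with a product of germs of the $S_i$. We compare these isomorphisms by Lemma \ref{l_mix}.

Let $J=\{i:\ S_i\sim S_1\}$. By part (1) of the lemma, the splitting of the tangent space into the planes with indices in $J$ and the remaining planes does not depend on $g$. So $\sum_{i\in J}f_i^*\omega_i$ is $G$-invariant. It descends to a non-zero holomorphic 2-form on $Y$ of generic rank $2|J|$. As $Y$ is hyper-K\"ahler, $|J|=n$. Thus $Y\sim S_i^n$ for every $i$, and we are done if some $S_i$ has a flexible point.

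Otherwise, by part (2), the group $G$ permutes the foliations $\ker df_i$ and the forms $f_i^*\omega_i$. The same argument with ranks shows that it does so transitively. It therefore permutes the algebraic closures $E_i$ of the fields $\C(S_i)$ in $\C(\Gamma)$. Let $G'$ be the stabiliser of $E_1$, and let $S$ be a smooth projective model of $E_1^{G'}$. The form $f_1^*\omega_1$ descends to a holomorphic form on $S$, and $Y\sim S^n$. The $n$ translates of the map $\Gamma\dashrightarrow S$ define a dominant map $Y\dashrightarrow S^{[n]}$. Pulling back 1-forms and pluricanonical forms, and using
$$
H^0(S^{[n]},mK)=\Sym^nH^0(S,mK),
$$
we find that $S$ is regular and that all its plurigenera are equal to $1$. So we may assume that $S$ is a K3 surface.

By \cite[Theorem A]{CG}, a projective K3 surface has one-parameter families of integral curves of geometric genus one with arbitrarily large self-intersection. Take two families with different self-intersections. Their members through a general point $p$ are transverse there, since otherwise the two local foliations would coincide. After base change and resolution, each family is an elliptic surface with a section, generically finite over $S$. Locally over the base its 2-form is $c(t)\,dt\wedge d\zeta$, where $\zeta$ is a flat coordinate on the fibres. So the relation $z_1+z_2+z_3=0$ on the fibres defines a triangle germ at $p$, as in \cite{V}, and its direction is tangent to the fibre. Hence $p$ is flexible.
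\end{proof}

\subsection{Technical lemmas: the tenfold}

It remains to construct the cycles used in the proof of Theorem \ref{th_four}.

\begin{lemma}
\label{l_tenfold}
Every projective fourfold of $K3^{[2]}$ type is birational to a fourfold $X$ of the same type which sits in a diagram (\ref{diag}), obtained from the original one by locally trivial deformations of $M$. Both $X$ and $Z$ are projective.
\end{lemma}

\begin{proof}
In a locally trivial deformation of $M$, the reduced singular locus and the blow-up along it deform locally trivially. The map $X\times X\to X^{(2)}$ is the universal cover over the smooth locus. Locally over the base it therefore extends to a family of compact K\"ahler manifolds with an involution. By the Beauville--Bogomolov decomposition, these manifolds remain products of two fourfolds of $K3^{[2]}$ type. The involution exchanges the factors, as one sees on $H^2$. So the diagram persists, together with the types of the fibres of $\pi$ and the cohomological statements of Theorem \ref{th_OG}.

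The period map for locally trivial deformations of $M$ is surjective by \cite[Theorem 1.3]{BL}. Fourfolds of $K3^{[2]}$ type with Hodge isometric second cohomology are bimeromorphic \cite[Theorem 1.3 and \S9]{Mar}. Finally, $X$ and $Z$ have a divisor class of positive square, so they are projective \cite{Huy}.
\end{proof}

Let $\mathfrak q\in H^2(X,\Q)\otimes H^2(X,\Q)$ be the tensor dual to $q$, and let $c_2=c_2(X)$. We recall from \cite{OG2} that
\begin{equation}
\label{eq_fujiki}
\int_Xy^4=3q(y)^2,\qquad\int_Xc_2\,y^2=30q(y),\qquad\mathfrak q|_{\Delta_X}=\tfrac56c_2.
\end{equation}
Over $X\times X\smallsetminus\Delta_X$, the divisor $\Sigma$ pulls back to a $\P^1$-bundle $\tau$. By adjunction, the class $\Sigma$ restricts on it to the relative canonical class $K_\tau$. We have $\tau_*K_\tau=-2$ and $\tau_*K_\tau^2=0$. Since the diagonal has codimension four, $\tau_*K_\tau^3$ extends uniquely to a class $\theta\in H^4(X\times X,\Q)$.

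\begin{lemma}
\label{l_theta}
We have $\theta=8\mathfrak q+\frac23(c_2\otimes1+1\otimes c_2)$.
\end{lemma}

\begin{proof}
The class $\theta$ is flat and remains of Hodge type under all small deformations of $X$. So it is invariant under $SO(H^2(X))$. As $H^4(X,\Q)=\Sym^2H^2(X,\Q)$, we get
$$
\theta=\beta\mathfrak q+\gamma(c_2\otimes1+1\otimes c_2)
$$
with constants $\beta,\gamma$ independent of $X$. For $y\in H^2(X)$, Theorem \ref{th_OG} and (\ref{eq_fujiki}) give
$$
1620\,q(y)^3=\int_Z\Sigma^4y^6=\frac12\int_{X\times X}\theta\,(y_1+y_2)^6=(90\beta+1350\gamma)\,q(y)^3.
$$

For a second equation take $X=S_0^{[2]}$. Then $\tau$ is the projectivisation of the rank two bundle $\mathcal E$ with fibres $\mathrm{Ext}^1(I,J)$, so $\theta=2(4c_2(\mathcal E)-c_1(\mathcal E)^2)$ off the diagonal. The $K$-theory class of $\mathcal E$ extends to $X\times X$ as minus the class of the relative complex $R\mathrm{Hom}(I,J)$. This extension restricts to $[T_X]-2[\mathcal O_X]$ on the diagonal. Hence $\theta|_{\Delta_X}=8c_2$, that is, $\frac56\beta+2\gamma=8$. The two equations give $\beta=8$ and $\gamma=\frac23$.
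\end{proof}

\begin{lemma}
\label{l_three}
There are a two-dimensional pair $B$, compatible 7-cycles $\Omega_1,\Omega_2,\Omega_3$ from $2X$, $X$, $B\times B$ respectively to $Z$, and an ample class $h$ on $X$, such that in the notation (\ref{eq_ell}):
\begin{enumerate}
\item the general fibres $F_i\subset Z$ of these cycles satisfy $\ell^3F_i=-\ell'^3F_i\neq0$;
\item if $\rho(X)\geq2$, then $s\notin\Q$.
\end{enumerate}
\end{lemma}

\begin{proof}
Every projective fourfold of $K3^{[2]}$ type contains a uniruled prime divisor \cite[Theorem 1.1 and Remark 1.3]{CMP}. Let $D$ be a resolution of it on which the maximal rationally connected fibration $D\to B$ is a morphism, with $B$ smooth. The pull-back of $\sigma$ to $D$ is non-zero and comes from a form $\omega_B$ on $B$. So $B$ is a surface, and the general fibres give rational curves $R_b\subset X$. Two general curves $R_b,R_{b'}$ are disjoint: the two pull-backs of $\omega_B$ to $D\times_XD$ agree, so $D\times_XD$ does not dominate $B\times B$. The curves $R_b$ over a general ample curve in $B$ sweep out a Lagrangian surface $L\subset X$.

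Define $\Omega_1,\Omega_2,\Omega_3$ as the closures of the families whose general members are
$$
F_1=\pi^{-1}(2x),\qquad F_2=\tau^{-1}(\{x\}\times L),\qquad F_3=\tau^{-1}(R_b\times R_{b'}),
$$
the last two being pushed forward to $Z$. They are compatible, because $\sigma$ pulls back from $M$ to $\sigma_1+\sigma_2$ on $X\times X$.

On $F_1$ the class $h$ is trivial and $-\Sigma$ is ample, which gives (1) for $i=1$. For a surface $Q\subset X\times X$ disjoint from the diagonal we have
$$
\ell^3\cdot\tau^{-1}(Q)=-\ell'^3\cdot\tau^{-1}(Q)=s\int_Q\Bigl(6(h_1+h_2)^2-\frac{q(h)}6\,\theta\Bigr).
$$
Let $R\in\NS(X)_\Q$ be dual under $q$ to the class of $R_b$. By Lemma \ref{l_theta},
$$
\ell^3F_2=\frac s9\bigl(54\,h^2L-q(h)\,c_2L\bigr),\qquad
\ell^3F_3=\frac{4s}3\bigl(9q(h,R)^2-q(h)q(R)\bigr).
$$
The second number is positive by the Hodge index theorem.

We claim that the quadratic form $54\,h^2L-q(h)\,c_2L$ is not identically zero on $\NS(X)$. Since $L$ is Lagrangian, the transcendental classes lie in the kernel of the bilinear form $\int_Lyy'$. By (\ref{eq_fujiki}), the trace of this bilinear form with respect to $q$ is $\frac56c_2L$. If the claim failed, we would get $\frac56c_2L=\frac{\rho(X)}{54}c_2L$. As $\rho(X)\leq21$, this forces $c_2L=0$ and then $h^2L=0$, which is impossible for ample $h$.

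So (1) holds for every ample $h$ outside a quadric. If $\rho(X)\geq2$, choose a large prime and a residue class in $\NS(X)$ on which $6q$ is a non-square modulo this prime. This residue class contains ample classes outside the quadric, and they satisfy (2).
\end{proof}

We shall use two known results on $Z$. First, a parallel transport operator between hyper-K\"ahler manifolds which is a Hodge isometry on $H^2$ is induced by an effective cycle, which acts as an isomorphism of cohomology rings. This combines theorems of Verbitsky and Huybrechts, see \cite[Theorems 2.2 and 3.2]{Mar}. If the operator matches the symplectic forms, the cycle is compatible by (C1).

Second, let $\tilde H$ be the orthogonal sum of $H^2(Z,\C)$ and a hyperbolic plane $\langle e,e'\rangle$. The Lefschetz operators and their duals generate the Looijenga--Lunts--Verbitsky algebra $\mathfrak g=\mathfrak{so}(\tilde H)$. Its subalgebra $\mathfrak{so}(H^2)$ acts by derivations, and contains the operator equal to $(i-j)/2$ on $H^{i,j}$. By \cite{GKLR},
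\begin{equation}
\label{eq_LLV}
H^*(Z,\C)=V_{(5)}\oplus V_{(2,2)},
\end{equation}
where $V_\mu$ is the irreducible $\mathfrak g$-module of highest weight $\mu$, and $V_{(5)}$ is the subring generated by $H^2$.

\begin{proposition}
\label{prop_proj}
Assume that one of the following holds:
\begin{enumerate}
\item[(a)] $s\notin\Q$, $a=1$ and $\lambda=\ell'$;
\item[(b)] $s\in\Q$, $\rho(X)=1$, $a\in\Q^*$ and $\lambda=\ell$.
\end{enumerate}
Then there is a compatible 10-cycle $\Pi$ from $Z$ to $aZ$ such that
$$
\Pi_*\alpha=\Bigl(\int_Z\alpha\,\lambda^3(\sigma\bar\sigma)^2\Bigr)\,\ell^3\qquad\text{for all }\alpha\in H^6(Z,\R).
$$
\end{proposition}

\begin{proof}
Let $\eta\in\mathfrak{so}(H^2)$ act by $1$ on $\ell$, by $-1$ on $\ell'$, and by $0$ on their orthogonal complement. We call its eigenvalues \emph{levels}. Over $\C$ it is conjugate to the Hodge operator above. So the levels on $H^6$ are integers in $[-3,3]$, and the extreme eigenspaces are the lines spanned by $\ell^3$ and $\ell'^3$. The functional $\int\alpha\,\ell'^3(\sigma\bar\sigma)^2$ kills all levels except $3$, and it is non-zero on $\ell^3$ by the Fujiki relation. The symmetric statement holds for $\ell$ and level $-3$. It is enough to construct $\Pi$ up to a non-zero factor.

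\smallskip
\emph{Case (a).} By Pell's equation, $\Z h\oplus\Z\Sigma$ has an isometry multiplying $\ell$ by some $\mu>1$ and $\ell'$ by $\mu^{-1}$. Extend it by the identity on the orthogonal complement. After passing to a power, it is integral on $H^2(Z,\Z)$ and is a monodromy operator, since the monodromy group has finite index \cite{On}. It fixes $\sigma$, so it is induced by a compatible cycle $\Gamma$ acting as a ring automorphism.

The ring automorphism $\Gamma_*\mu^{-\eta}$ is trivial on $H^2$. Hence it commutes with $\mathfrak g$ and preserves the Poincar\'e pairing, so it is $\pm1$ on each summand of (\ref{eq_LLV}). Thus $\Gamma_*^2=\mu^{2\eta}$. The projector of $H^6$ onto level $3$ is a real polynomial in this operator, and we conclude by (C2).

\smallskip
\emph{Case (b), a fibration.} Here $\NS(Z)$ has rank two and is isotropic, so its isometry group is finite. Reflections in prime exceptional divisors are integral \cite[\S6]{Mar}, and two different ones would generate an infinite group. So $\Sigma$ is the only prime exceptional divisor. Since $q(\ell,\Sigma)>0$, the class $\ell$ lies in the boundary of the birational K\"ahler cone \cite[\S5]{Mar}. By \cite[Theorem 2.2]{MO}, a multiple of $\ell$ then defines a Lagrangian fibration over $\P^5$ on a birational hyper-K\"ahler model of $Z$. Birational maps induce parallel transport operators. So for the present statement we may replace $Z$ by this model, and we have $f:Z\to\P^5$.

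The Euler number of $Z$ is non-zero, so $f$ is not smooth. By \cite[Theorem 1.2 and Proposition 3.1]{HO}, its critical values form a hypersurface, and on the preimage of this hypersurface the leaves of the kernel of $\sigma$ are algebraic curves contained in fibres. Let $E$ be a prime divisor in this preimage, and let $C$ be the closure of a general leaf in $E$. From $E\ell^5=0$ we get $q(E,\ell)=0$, so $[E]$ is a non-zero multiple of $\ell$. Also $\ell C=0$, so $\ell'C\neq0$.

The pairs of points on a common general leaf sweep out a compatible 10-cycle in $Z\times_{\P^5}Z$. Let $N$ be the operator it induces on cohomology. Then $N$ commutes with multiplication by $\ell$, and
$$
N(1)=0,\qquad N(\ell)=0,\qquad N(\ell')=(\ell'C)\,[E]\in\Q^*\ell.
$$

\smallskip
\emph{Case (b), the operator $N$.} By (C1), $N$ commutes with multiplication by $\sigma$. The classes with this property form a Hodge substructure, so they include the transcendental part $H_{tr}=\langle\ell,\ell'\rangle^\perp$. Since $N$ preserves degrees, it also commutes with the corresponding dual Lefschetz operators. Put $\tilde H_{tr}=H_{tr}\oplus\langle e,e'\rangle$, a space of dimension $24$. We obtain that $N$ commutes with $\mathfrak{so}(\tilde H_{tr})$, and hence with the abelian subalgebra $\mathfrak n=\ell\wedge\tilde H_{tr}$ of $\mathfrak g$.

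Write $N=\sum N_j$, where $N_j$ raises levels by $j$. Each non-zero $N_j$ is then a highest weight vector of a copy of $V_{(j)}$ in $\mathrm{End}\,H^*(Z)$. Hence $j\geq0$. We have $N_1=0$, because
$$
V_{(1)}\otimes V_{(5)}=V_{(6)}\oplus V_{(5,1)}\oplus V_{(4)},\qquad
V_{(1)}\otimes V_{(2,2)}=V_{(3,2)}\oplus V_{(2,2,1)}\oplus V_{(2,1)}
$$
contain no summand of (\ref{eq_LLV}). The operator $N_0$ is zero on $V_{(5)}$, as $N(1)=0$, and is a real scalar $b$ on $V_{(2,2)}$. If $b\neq0$, we replace $N$ by $N-N^2/b$, which does not change $N(\ell')$. Now $N=N_2+N_3+\cdots$. So on $H^6$ we have $N^3=N_2^3$, and this operator kills all levels except $-3$.

It remains to check that $N_2^3(\ell'^3)\neq0$. Rescale $\ell'$ so that $q(\ell,\ell')=1$, and let $(v_i)$ be an orthonormal basis of $\tilde H_{tr}$. The module $V_{(5)}$ is the degree five part of $\Sym\,\tilde H/(2\ell\ell'+\sum v_i^2)$, and the cohomology class $\ell'^3$ corresponds to a multiple of $\ell'^3e^2$. The operator
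$$
\square=\sum_i(\ell\,\partial_{v_i}-v_i\,\partial_{\ell'})^2
$$
commutes with $\mathfrak{so}(\tilde H_{tr})$ and with $\mathfrak n$, and a direct calculation gives
$$
\square(\ell^i\ell'^je^m)=-2j(j+m+11)\,\ell^{i+1}\ell'^{j-1}e^m.
$$
The vector $\ell'^5$ generates $V_{(5)}$ under $\mathfrak n$. Its image under $N_2$ is an $\mathfrak{so}(\tilde H_{tr})$-invariant of level $-3$. The levels on $V_{(2,2)}$ lie in $[-2,2]$, so this image is a multiple of the monomial $\ell\ell'^4$. Therefore $N_2=c\,\square$ on $V_{(5)}$, and $c\neq0$ since $N_2(\ell')\neq0$. The formula for $\square$ gives $N_2^3(\ell'^3)\neq0$. By (C2), this proves (b) for $a=1$.

\smallskip
\emph{Case (b), arbitrary $a$.} We use multiplication on the fibres. Over the open set of regular values of $f$, the manifold $Z$ is a torsor under an abelian scheme $\mathcal A$, which is a quotient of the cotangent bundle of the base. The canonical form of this bundle descends to a form $\sigma_{\mathcal A}$, and pull-back of $\sigma_{\mathcal A}$ is additive for the group law. For a local section $y$ of $f$, the map $z\mapsto z-y(f(z))$ pulls $\sigma_{\mathcal A}$ back to $\sigma-f^*y^*\sigma$.

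Summing over the branches of an algebraic multisection of degree $\delta$, we get a generically finite map $\nu:Z\dashrightarrow\mathcal A$. The trace $\sum y^*\sigma$ is a holomorphic 2-form on $\P^5$, so it is zero, and $\nu^*\sigma_{\mathcal A}=\delta\sigma$. Write $a=m/m'$. Over a small Zariski open set of the base consider the relation $m'\nu(z)=m\nu(z')$, and let $\Gamma_a\subset Z\times_{\P^5}Z$ be its closure. It is compatible from $Z$ to $aZ$, has positive degree, and commutes with multiplication by $\ell$. So it multiplies $\ell^3$ by a positive number. Composing the cycle obtained for $a=1$ with $\Gamma_a$ finishes the proof.
\end{proof}

\end{document}
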